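\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\te}{\tilde\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\Hd}{{\dot H}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
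\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Blow-up exponents of the critical NLS]{All blow-up exponents of the critical NLS near the ground state in one dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The subject of this paper is the $L^2$-critical equation
\begin{equation}\label{eq:NLS}
i\partial_tu+\partial_x^2u=-|u|^4u
\end{equation}
on the line. Its $H^1$ solutions conserve $M(u)=\|u\|_2^2$ and $E(u)=\frac12\|u_x\|_2^2-\frac16\|u\|_6^6$. The ground state
\[ Q(x)=3^{\frac14}\cosh^{-\frac12}(2x),\qquad -Q''+Q=Q^5, \]
marks the threshold for singularities: solutions with $M(u)<M(Q)$ are global \cite{W1}. We ask how fast a solution with
\begin{equation}\label{eq:mass}
M(u)<M(Q)+\alpha
\end{equation}
can blow up when $\alpha>0$ is small. A solution which blows up at a time $T<\infty$ is said to have the {\em blow-up exponent} $\nu\in\R$ if $\|u_x(t)\|_2=(T-t)^{-\nu+o(1)}$ as $t\to T$.

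\begin{theorem}\label{thm:main}
There exists $\alpha_0>0$ such that for every $0<\alpha\le\alpha_0$ the set of blow-up exponents of the $H^1$ solutions of \eqref{eq:NLS} satisfying \eqref{eq:mass} is exactly
\[ \{\tfrac12\}\cup\{1\}\cup[2,\infty). \]
\end{theorem}

No symmetry, decay, or additional smoothness is assumed here. The first two values are classical. The exponent $1$ is that of the pseudo-conformal image of $e^{it}Q$. Large families of such solutions were found by Bourgain and Wang \cite{BW} and by Krieger and Schlag \cite{KS2}; see \cite{MRS} for their instability. The exponent $\frac12$ is that of the log-log law
\begin{equation}\label{eq:loglog}
\|u_x(t)\|_2\asymp\Big(\frac{\log|\log(T-t)|}{T-t}\Big)^{\frac12}.
\end{equation}
It was obtained by Perelman \cite{Per} for special data, and by Merle and Rapha\"el \cite{MR1}, \cite{MR2} for all solutions of negative energy satisfying \eqref{eq:mass}. Moreover, by Rapha\"el \cite{Ra} and \cite{MR2}, if $\alpha$ is small then every $H^1$ solution with \eqref{eq:mass} which blows up at $T<\infty$ obeys either \eqref{eq:loglog} or
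\begin{equation}\label{eq:Ra}
\|u_x(t)\|_2\ge c(u)(T-t)^{-1}\quad\text{for $t$ near $T$.}
\end{equation}
The asymptotic profile in the second case is studied in \cite{MR3}, but these works leave its possible speeds undetermined. Martel and Rapha\"el \cite{MaR} point to the existence of faster solutions as a long-standing problem. Their own example gains a logarithm and needs at least two bubbles.

The main part of Theorem~\ref{thm:main} is the gap between $1$ and $2$. It follows from a trichotomy which does not require an exponent to exist.

\begin{theorem}\label{thm:tri}
Let $u$ be an $H^1$ solution with $M(u)<M(Q)+\alpha_0$ which blows up at $T<\infty$. Set $n(t)=\|u_x(t)\|_2$ and $n_*(t)=\inf_{[t,T)}n$. Then exactly one of the following holds as $t\to T$:
\begin{enumerate}
\item[(i)] the log-log law \eqref{eq:loglog};
\item[(ii)] $(T-t)n(t)=c+O((T-t)^{\frac12})$ for some $0<c<\infty$;
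\item[(iii)] $n(t)\gtrsim(T-t)^{-\frac32}$ and $\displaystyle\int^T(T-t)\,\frac{n(t)^3}{n_*(t)^2}\,dt=\infty$.
\end{enumerate}
\end{theorem}

If $u$ has the exponent $\nu$, then the integrand in (iii) is $(T-t)^{1-\nu+o(1)}$, so that (iii) forces $\nu\ge2$. The next theorem shows that this is optimal, and the two together give Theorem~\ref{thm:main}. Let $\Sigma=\{g\in H^1\::\:xg\in L^2\}$.

\begin{theorem}\label{thm:exist}
Let $\ell(t)=t^\nu$ with $\nu>2$, or $\ell(t)=t^2|\log t|^{-6}$. For every $\alpha>0$ there is an even solution $u\in C([0,T),\Sigma)$ satisfying \eqref{eq:mass} such that $\|u_x(t)\|_2\asymp\ell(T-t)^{-1}$ as $t\to T$.
\end{theorem}

By the pseudo-conformal symmetry there is a counterpart for global solutions.

\begin{cor}\label{cor:global}
A solution $v\in C([0,\infty),\Sigma)$ with $M(v)<M(Q)+\alpha_0$ is either bounded in $H^1$ or satisfies $\|v(t)\|_{H^1}\gtrsim t^{\frac12}$. The numbers $a$ for which one of these solutions has $\|v(t)\|_{H^1}=t^{a+o(1)}$ form the set $\{0\}\cup[1,\infty)$.
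\end{cor}

Here is where the number $2$ comes from. In the regime \eqref{eq:Ra} the solution consists of a soliton of width $\lambda(t)$ and of radiation which is bounded in $H^1$. The linearized operator has no resonances at the edges of its essential spectrum. Long waves therefore see the soliton as a reflecting obstacle, whose radius is $\mathfrak a_0\lambda$ for even waves and $\mathfrak a_1\lambda$ for odd ones. We derive the approximate law
\begin{equation}\label{eq:law}
\lambda^3\ddot\lambda=K-\kappa\big(\mathfrak a_0|z_0|^2+\mathfrak a_1|z_1|^2\big),\qquad\kappa>0,
\end{equation}
where $z_0,z_1$ are the amplitudes of these waves and $K$ measures the mass which the soliton lacks in comparison with $Q$. The scattering lengths $\mathfrak a_j$ can be computed in closed form, and both are positive. Thus, the pressure of the radiation only accelerates the collapse, and a soliton can reach $\lambda=0$ with speed zero only by means of a deficit $K>0$. This deficit has to be filled by the time $T$. Mass is first exchanged at cubic order, and a wave of bounded energy has amplitude $O(\lambda)$ in the frame of the soliton. For monotone $\lambda$ this suggests $K\les\lambda^3$, hence $\ddot\lambda\les1$ and $\lambda\les(T-t)^2$. Conversely, a sequence of wave packets aimed at the soliton realizes this exchange, and this proves Theorem~\ref{thm:exist}. We do not decide whether $n(t)\asymp(T-t)^{-2}$ can occur, nor whether the power $\frac32$ in (iii) is optimal for oscillating $\lambda$.

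The linear input is the scattering theory of Krieger and Schlag \cite{KS1}. It was developed there for the supercritical powers but includes the critical one, for which the spectral properties are due to Perelman \cite{Per}. Several other ideas are borrowed. The six-parameter ansatz is of the kind used in \cite{Per}, \cite{KS2}, \cite{MRS}. Our definition of $K$ rests on Bogoliubov's number of quasi-particles, and a related quadratic cancellation is exploited in \cite{KS2}. The use of the operator $S$ below to remove a phase goes back to Buslaev and Perelman \cite{BP}. The construction relies on the flatness argument of \cite{BW}, the compactness method of Merle \cite{Mer}, and Banica's \cite{Ban} form of the Gagliardo--Nirenberg inequality. Continua of rates are known for other critical equations, see \cite{KST}, \cite{MMR}, \cite{MP}.

Sections~\ref{sec:mod}--\ref{sec:ode} prove Theorem~\ref{thm:tri}, and Sections~\ref{sec:one} and~\ref{sec:many} prove Theorem~\ref{thm:exist} and the corollary. The linear results are stated in Section~\ref{sec:lin} and proved in the last two sections.

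{\bf Notation:} We regard $L^2(\R;\C)$ as a real Hilbert space with $\la g,h\ra=\Re\int g\bar h$, write $g=g_1+ig_2$, and call real-linear maps operators. Set $f(u)=|u|^4u$, $\Lambda=\frac12+y\partial_y$ and $V_Q=\|yQ\|_2^2$. The space $L^2_m$ has the norm $\|g\|_{(m)}=\|\la y\ra^mg\|_2$, and $H^j_m$ is defined similarly. Finally,
\[ \|g\|_\loc=\|g\|_{(-5)},\qquad\|g\|_\Hd=\|g'\|_2+\|g\|_{(-2)},\qquad\text{so that}\quad|g(y)|\les\la y\ra^{\frac12}\|g\|_\Hd. \]

\section{The linearized problem and the edge of the spectrum}\label{sec:lin}

Write $f(Q+g)=Q^5+5Q^4g_1+iQ^4g_2+N(g)$. The quadratic part of $N$ is
\[ N_2(g)=Q^3(10g_1^2+2g_2^2+4ig_1g_2), \]
which is the gradient of $F_3(g)=\int Q^3(\frac{10}3g_1^3+2g_1g_2^2)$. Let
\[ L_+=-\partial_y^2+1-5Q^4,\quad L_-=-\partial_y^2+1-Q^4,\quad Lg=L_+g_1+iL_-g_2. \]
The linearized flow is generated by $\cL=-iL=\cL_0+\cV$, where $\cL_0=i(\partial_y^2-1)$. On vectors $\binom g{\bar g}$ one has $\cL=-i\mathcal H$, with $\mathcal H$ the operator of \cite{KS1} for $\sigma=2$. By \cite[Proposition~9.2 and its proof]{KS1}, the spectrum of $\mathcal H$ is $\{0\}\cup(\R\setminus(-1,1))$, zero is the only eigenvalue, and $\mathcal H\mp1$ has no bounded null vector. The root space of $\cL$ is
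\[ X_0={\rm span}_\R\{iQ,\ \Lambda Q,\ iy^2Q,\ \rho,\ Q',\ iyQ\}, \]
where $\rho$ is the even decaying solution of $L_+\rho=\frac14y^2Q$, see \cite{W2}. Let $P_0$ be the Riesz projection onto $X_0$ and $P_c=1-P_0$, so that $\Ran P_c=(iX_0)^\perp$. Since $L_+\Lambda Q=-2Q$,
\begin{equation}\label{eq:const}
\la Q,\Lambda Q\ra=0,\qquad\la y^2Q,\Lambda Q\ra=-V_Q,\qquad\la\rho,Q\ra=\tfrac18V_Q.
\end{equation}
The group $e^{s\cL}P_c$ is bounded on $L^2$ by \cite[Lemma~6.11]{KS1}, and hence on $H^1$ because it preserves $\la Lg,g\ra$. As $\cL^4P_0=0$, we get $\|e^{s\cL}\|_{H^1\to H^1}\les\la s\ra^3$.

We call an operator {\em localizing} if it is bounded from $H^j_{-m}$ to $H^j_m$ for $j=0,1$ and all $m$. The linearized flow does not conserve the mass, but it conserves a localizing perturbation of it.

\begin{prop}\label{prop:number}
There is a bounded operator $S=P_cSP_c$ which commutes with $\cL$ and satisfies $S^2=-P_c$, such that $\cN:=iS$ is symmetric and $\cB:=\cN-1$ is localizing. Moreover,
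\begin{align}
\la g,\cV g\ra+\la\cB g,\cL g\ra&=0&&\text{for }g\in H^1_{-m},\ m\ge0,\label{eq:cons}\\
\la(L-\cN)g,g\ra&\asymp\|g\|_\Hd^2&&\text{for }g\in H^1\cap\Ran P_c.\label{eq:coer}
\end{align}
\end{prop}

The sign in \eqref{eq:law} comes from the following fact.

\begin{prop}\label{prop:length}
The system $L_+A=B$, $L_-B=A$ has an even real solution $(A_0,B_0)$ and an odd real solution $(A_1,B_1)$ such that
\[ A_j(y),\ B_j(y)=y-\mathfrak a_j+O(e^{-y})\quad\text{as }y\to+\infty,\qquad\mathfrak a_0>0,\quad\mathfrak a_1>0. \]
These asymptotics may be differentiated.
\end{prop}

For $\zeta\in\C^2$ set $\Phi\zeta=\sum_j(A_j\Re\zeta_j+iB_j\Im\zeta_j)$. Then $\cL\Phi\zeta=\Phi(-i\zeta)$. Fix a real-linear map $g\mapsto z(g)\in\C^2$, given by pairings with $C_c^\infty$ functions, for which $z(\Phi\zeta)=\zeta$. The local distance to $\Ran\Phi$ is detected by an operator which commutes with the flow.

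\begin{prop}\label{prop:D}
One has $\cB\Phi=(L-1)\Phi$. There is an operator $\cD=P_c\cD$, bounded on $H^1$ and on every $L^2_m$, which commutes with $\cL$ and satisfies
\begin{gather}
\|\cD g\|_2+\|[\cD,\Lambda]g\|_2+\|[\cD,\partial_y]g\|_2+\|[\cD,i]g\|_2\les\|g\|_\Hd,\label{eq:D1}\\
\|P_cg-\Phi z(P_cg)\|_\loc\les\|\cD g\|_{(-2)}.\label{eq:D2}
\end{gather}
\end{prop}

Next come the local decay estimates in a moving frame. It is essential that the second one does not involve the $L^2$ norm of the data.

\begin{prop}\label{prop:smooth}
There is $\delta_0>0$ with the following property. Let $J=[s_0,s_1]$ and $\cA=a_1(s)\Lambda+a_2(s)\partial_y+a_3(s)i$, with real continuous coefficients such that $\int_J(|a_1|+|a_2|)\,ds\le\delta_0$ and $|a_3|\le\delta_0$. If $g\in C(J,H^1)$ solves $g_s=\cL g+\cA g+G_1+G_2$, then on $J$
\begin{align*}
\|g\|_{L^2_sL^2_{-2}}&\les\|g(s_0)\|_2+\|G_1\|_{L^2_sL^2_2}+\|G_2\|_{L^1_sL^2}+\|P_0g\|_{L^2_sL^2},\\
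\|g\|_{L^4_sL^2_{-2}}&\les\|g(s_0)\|_\Hd+\|G_1\|_{L^4_sL^2_2}+\|G_2\|_{L^1_s\Hd}+\|P_0g\|_{L^4_sL^2}.
\end{align*}
\end{prop}

The last statement is only needed for Theorem~\ref{thm:exist}. Let $\cE(U)=iU_s+U_{yy}+f(U)$. The pseudo-conformal transform of a function $g(\theta,\xi)$, with time variable $\theta$, is
\begin{equation}\label{eq:lens}
\cT g(s,y)=|s|^{-\frac12}e^{\frac{iy^2}{4s}}g\Big(-\frac1s,\frac ys\Big),\qquad\text{and}\qquad\cE(\cT g)=s^{-2}\cT\cE(g).
\end{equation}

\begin{prop}\label{prop:wave}
There are even solutions $\psi,\psi^\sharp$ of $g_s=\cL g$, bounded in $H^2$ and with $\|y\psi(s)\|_2\les\la s\ra$, and even functions $g^\pm\in C_c^\infty(\R\setminus\{0\})$, such that for all $m$
\[ \|e^{is}\psi(s)-\cT(e^{i\theta\partial^2}g^\pm)(s)\|_\Sigma+\|\psi^\sharp(s)-i\psi(s)\|_\Sigma=O(|s|^{-m})\quad\text{as }s\to\pm\infty, \]
and $\int_\R\la N_2(\psi),\psi^\sharp\ra\,ds=-1$.
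\end{prop}

\section{The modulation equations and the excess mass}\label{sec:mod}

In Sections~\ref{sec:mod}--\ref{sec:ode}, $u$ is a solution as in Theorem~\ref{thm:tri} for which \eqref{eq:loglog} fails. Thus \eqref{eq:Ra} holds. After rescaling, $|E(u)|\le1$. By the variational characterization of $Q$, for small $\alpha_0$ and $t$ near $T$ the function $u(t)$ is as close to $Q$ in $H^1$ as we wish, up to phase, translation and scaling; see \cite{MR1}. The implicit function theorem then gives $C^1$ parameters $\lambda,x_0,\gamma,b,\beta,\eta$ such that
\begin{equation}\label{eq:dec}
u=\lambda^{-\frac12}e^{i\gamma}e^{i\varphi}(Q+\eta\rho+\eps)(y),\quad y=\frac{x-x_0}\lambda,\quad\varphi=\beta y-\frac b4y^2,\quad P_0\eps=0.
\end{equation}
Indeed, the six conditions pair $u$ with smooth families of Schwartz functions, and the six tangent directions form a basis of $X_0$. Put $\te=e^{i\varphi}\eps$. Then $b,\beta,\eta$ and $\|\te\|_{H^1}$ are small, and $\lambda\asymp n^{-1}\le C(u)(T-t)$.

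Let $ds=\lambda^{-2}dt$, and set $a_1=\lambda_s/\lambda$, $a_2=(x_0)_s/\lambda$, $a_3=1-\gamma_s$. Substituting \eqref{eq:dec} into \eqref{eq:NLS} yields
\begin{equation}\label{eq:eps}
\eps_s=\cL\eps+\cM\eps+\Psi+\eta\cM\rho+iN(\eta\rho+\eps).
\end{equation}
Here $\cM=i(\frac14m_1y^2+m_2y+m_3)+m_4\Lambda+m_5\partial_y$ and $\Psi=\cM Q-\frac i4\eta y^2Q-\eta_s\rho\in X_0$, and the coefficients are determined by
\begin{equation}\label{eq:m}
\begin{gathered}
m_4=a_1+b,\qquad m_5=a_2-2\beta,\qquad m_3=a_3+\beta^2+\beta m_5,\\
\lambda(b/\lambda)_s=m_1+bm_4,\qquad\lambda(\beta/\lambda)_s=-m_2-\tfrac12bm_5.
\end{gathered}
\end{equation}
We define the {\em excess mass} $I$ of the soliton, and a small quantity $Z$, by
\[ I=M(u)-M(Q)-\la\cN\eps,\eps\ra,\qquad Z=(\lambda^2+|I|)^{\frac12}. \]
With $\kappa=4/V_Q$, it follows from \eqref{eq:const} and $\la\eps,Q\ra=0$ that
\begin{equation}\label{eq:I}
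I=\kappa^{-1}\eta-\la\cB\eps,\eps\ra+2\eta\la\rho,\eps\ra+\eta^2\|\rho\|_2^2.
\end{equation}

\begin{lemma}\label{lem:energy}
One has $|b|+|\beta|+\|\te\|_\Hd\les Z$, $|\eta|\les Z^2$, and $I\ge-C\lambda^2$.
\end{lemma}
\begin{proof}
Let $X=|b|+|\beta|+|\eta|+\|\te\|_\Hd$ and $Q+g=e^{i\varphi}(Q+\eta\rho+\eps)$. Since $Q$ is a critical point of $E+\frac12M$ and $E(Q)=0$,
\[ 2\lambda^2E(u)+M(u)-M(Q)=\la Lg,g\ra+O(\|g\|_{H^1}X^2), \]
where we used $\|g\|_6^6\les\|g\|_2^4\|g'\|_2^2$. Up to rapidly decaying functions of size $X^2$ we have $P_0g=i\varphi Q+\eta\rho$ and $P_cg=\te$. Also $\|\te-\eps\|_\loc\les X^2$, so that $\la\cN\eps,\eps\ra=\la\cN P_cg,P_cg\ra+O(X^3)$. The two projections of $g$ are orthogonal for the form $L$, and $\la L_-(\varphi Q),\varphi Q\ra=\int\varphi'^2Q^2$. Hence
\[ 2\lambda^2E(u)+I=\la(L-\cN)P_cg,P_cg\ra+\beta^2M(Q)+\tfrac14b^2V_Q+O\big(\eta^2+(X+\|g\|_{H^1})X^2\big). \]
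By \eqref{eq:I}, $|\eta|\les|I|+\|\eps\|_\loc^2$. Together with \eqref{eq:coer} this gives
\[ b^2+\beta^2+\|\te\|_\Hd^2\les2\lambda^2+I+CI^2, \]
and all three claims follow.
\end{proof}

Define a quadratic and a cubic form by
\[ q_2(g)=\la\cB g,g\ra+\la N_2(g),\Lambda Q\ra,\qquad q_3(g)=-2\la\cN g,iN_2(g)\ra. \]

\begin{lemma}\label{lem:mod}
One has
\begin{gather}
|m_1-\eta|+|m_2|+\dots+|m_5|+|\eta_s|\les\|\eps\|_\loc^2+Z^4,\label{eq:mod}\\
m_1=\kappa(I+q_2(\eps))+O(Z^3),\label{eq:m1}\\
I_s=q_3(\eps)+O(Z^2\|\eps\|_\loc^2+Z^5).\label{eq:Is}
\end{gather}
Furthermore, with $\cA=a_1\Lambda+a_2\partial_y+a_3i$,
\begin{equation}\label{eq:te}
\te_s=\cL\te+\cA\te+\cG+if(\te),\qquad\|\cG\|_{(2)}+\|P_0\te\|_2+\|\te-\eps\|_\loc\les Z^2.
\end{equation}
\end{lemma}
\begin{proof}
The left-hand side of \eqref{eq:mod} is comparable to $\|\Psi\|_2$, and
\[ \Psi=-P_0\big(\cM\eps+\eta\cM\rho+iN(\eta\rho+\eps)\big). \]
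This proves \eqref{eq:mod} after absorbing small terms. Next, $|\eps|\les\min(1,Z\la y\ra^{\frac12})$ and
\begin{equation}\label{eq:N}
|N(\eta\rho+\eps)-f(\eps)-N_2(\eps)|\les e^{-|y|/2}(|\eta||\eps|+\eta^2+|\eps|^3).
\end{equation}
Pairing \eqref{eq:eps} with $i\Lambda Q$ therefore gives $\kappa^{-1}(m_1-\eta)=\la N_2(\eps),\Lambda Q\ra+O(Z^3)$. In view of \eqref{eq:I} this is \eqref{eq:m1}. Conjugation by $e^{i\varphi}$ turns \eqref{eq:eps} into
\[ \te_s=\cL_0\te+\cA\te+e^{i\varphi}\big[\cV\eps+\Psi+\eta\cM\rho+iN(\eta\rho+\eps)\big], \]
which implies \eqref{eq:te}. We differentiate $\|\eps\|_2^2=\|\te\|_2^2$ by means of this equation, and $\la\cB\eps,\eps\ra$ by means of \eqref{eq:eps}. Because of \eqref{eq:cons} and $\cN\Psi=0$, the result is
\[ -\tfrac12I_s=\la\cB\eps,\cM\eps\ra+\la\cN\eps,\eta\cM\rho+iN(\eta\rho+\eps)\ra. \]
The first term is $O(|\eta|\|\eps\|_\loc^2+Z^2\|\Psi\|_2)$. Since $\la\eps,if(\eps)\ra=0$, \eqref{eq:Is} now follows from \eqref{eq:mod} and \eqref{eq:N}.
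\end{proof}

\section{The radiation: A priori bounds and averaging}\label{sec:rad}

Set $z=z(\eps)$ and $r=\|\eps-\Phi z\|_\loc+Z^2$. By Lemma~\ref{lem:energy} and \eqref{eq:eps},
\begin{equation}\label{eq:z}
|z|\les\|\eps\|_\loc\les|z|+r\les Z,\qquad|z_s+iz|\les r.
\end{equation}
For a compact interval $J$ of values of $s$ let $Z_J=\max_JZ$. We call $J$ {\em short} if
\[ \int_J(|a_1|+|a_2|)\,ds\le\delta_0\qquad\text{and}\qquad Z_J^2|J|\le1. \]
Note that $|a_1|+|a_2|\les Z$ and $|a_3|\les Z^2$.

\begin{lemma}\label{lem:short}
If $J$ is short, then $\|z\|_{L^4(J)}+\|r\|_{L^2(J)}\les Z_J$.
\end{lemma}
\begin{proof}
We have $\|\te\|_\infty^4\les\|\te\|_2^2\|\te_y\|_2^2\les Z^2$, and so $\|f(\te)\|_\Hd\les Z^3$. The $L^4$ estimate of Proposition~\ref{prop:smooth}, applied to \eqref{eq:te}, gives the bound on $z$. The function $h=\cD\te$ satisfies $P_0h=0$, $\|h\|_2\les Z$, and
\[ h_s=\cL h+\cA h+\cD\cG+\big([\cD,\cA]\te+\cD(if(\te))\big). \]
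By \eqref{eq:D1} the last bracket is $O(Z_J)$ in $L^1_sL^2$, while $\cD\cG$ is $O(Z_J)$ in $L^2_sL^2_2$. Hence $\|h\|_{L^2_sL^2_{-2}}\les Z_J$. Finally, $r\les\|h\|_{(-2)}+Z^2$ by \eqref{eq:D2} and \eqref{eq:te}.
\end{proof}

So far all implicit constants were absolute. We now use \eqref{eq:Ra}.

\begin{lemma}\label{lem:apriori}
One has $Z\le C(u)\lambda$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:energy} it suffices to bound $R=I/\lambda^2$ from above. Where $R\ge1$ we have $Z\asymp\sqrt I$. There we use the time $d\sigma=\sqrt{\kappa I}\,ds$ and the bounded function $w=b/\sqrt{\kappa I}$. By \eqref{eq:m} and Lemma~\ref{lem:mod},
\[ w_\sigma=1-w^2+O(Z^{-2}\|\eps\|_\loc^2+Z),\quad(\log I)_\sigma=O(Z),\quad(\log\lambda)_\sigma=-w+O(Z). \]
An interval of length at most one in $\sigma$ is a union of boundedly many short intervals of length $O(Z^{-1})$ in $s$. On it $\int\|\eps\|_\loc^2\,ds\les Z^{\frac32}$ by Lemma~\ref{lem:short}. The error term in the equation for $w$ thus has integral $O(Z^{\frac12})$ there, which is small.

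Suppose that $R$ is unbounded, and consider the first time at which it reaches a large value $R_1$. At that time $R_\sigma\ge0$, so $w\ge-CZ$. Since $1-w^2\ge0.64$ for $|w|\le0.6$, the function $w$ stays above $-0.1$, reaches $0.6$ within one unit of $\sigma$, and stays above $\frac12$ afterwards, all this for as long as $R\ge1$. But then $(\log R)_\sigma=2w+O(Z)$ shows that $R\ge R_1/2$ until the time $T$. Moreover $\sigma\to\infty$, because $\lambda\to0$. Hence $-\lambda_t=(b-m_4)/\lambda\gtrsim\sqrt{R_1}$ near $T$. For large $R_1$ this contradicts $\lambda\le C(u)(T-t)$.
\end{proof}

From now on constants may depend on $u$. We use $\tau=T-t$ as the variable, take it small, and denote $d/d\tau$ by a prime. By the preceding lemmas $|\lambda'|+|x_0'|\les1$ and
\begin{equation}\label{eq:n}
\lambda n=\|Q'\|_2+O(\lambda).
\end{equation}
Starting from either end, cut an interval $[\tau_1,\tau_2]$ into pieces $J$ on which the integral of $|a_1|+|a_2|$ in $s$ equals $\delta_0$, and one remaining piece. On each of them $\lambda\asymp Z_J$, they are all short, and
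\begin{equation}\label{eq:sum}
\sum_JZ_J^k\les\min_{i=1,2}\lambda(\tau_i)^k+\int_{\tau_1}^{\tau_2}\lambda^{k-1}(|\lambda'|+|x_0'|)\,d\tau,\qquad k=1,3.
\end{equation}

For a form $q$ of degree $k$, let $\bar q(z)$ be the mean of $q(\Phi(e^{i\theta}z))$ over $\theta$. Expanding into monomials in $z,\bar z$ and using \eqref{eq:z}, we find a real homogeneous polynomial $\hat q$ of degree $k$ with
\begin{equation}\label{eq:avg}
\frac d{ds}\hat q(z)=q(\Phi z)-\bar q(z)+O(|z|^{k-1}r).
\end{equation}
Clearly $\bar q_3=0$. Besides $q_2$ we need a Morawetz form. Fix a smooth, odd, nondecreasing $\omega$ with $\omega(y)=1$ for $y\ge1$, and let
\[ q_M(g)=\int\Big(2\omega_y|g_y|^2-\tfrac12\omega_{yyy}|g|^2+\omega\,(Q^4)_y(5g_1^2+g_2^2)\Big)\,dy. \]

\begin{lemma}\label{lem:mean}
One has $\bar q_2(z)=\mathfrak a_0|z_0|^2+\mathfrak a_1|z_1|^2$ and $\bar q_M(z)=2|z|^2$.
\end{lemma}
\begin{proof}
By parity there are no cross terms, so we consider one pair $(A,B)$ and $|z|=1$. Let $H=A_y^2+B_y^2-(A-B)^2+Q^4(5A^2+B^2)$. The equations for $A,B$ give
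\[ H_y=(Q^4)_y(5A^2+B^2),\qquad\tfrac12(A^2+B^2)_{yy}=2(A_y^2+B_y^2)-H, \]
and $H\to2$ exponentially at $\pm\infty$. Therefore $\bar q_M=\frac12\int(\omega H)_y=2$. Since $\cB\Phi=(L-1)\Phi$,
\begin{align*}
\bar q_2&=\frac12\int\Big(-(A-B)^2+\big(Q^4+\tfrac y2(Q^4)_y\big)(5A^2+B^2)\Big)\,dy\\
&=\frac14\int(yH-AA_y-BB_y)_y\,dy=\mathfrak a,
\end{align*}
because the last bracket tends to $\pm2\mathfrak a$ at $\pm\infty$.
\end{proof}

We can now give the rigorous form of \eqref{eq:law}. Define
\begin{gather*}
p=\frac{b-\kappa\hat q_2(z)}\lambda,\qquad K=-\kappa(I-\hat q_3(z)),\\
F(\tau)=\int_0^\tau\frac{|z|^2}{\lambda^3},\qquad G(\tau)=\int_0^\tau\Big(1+\frac{r^2}{\lambda^3}\Big).
\end{gather*}

\begin{prop}\label{prop:red}
After a Galilei transform of $u$, the following holds for small $\tau$, with some $c>0$:
\begin{gather}
\lambda\les\tau,\qquad|p|\les1,\qquad|K|\les\lambda^2,\qquad G\les\tau,\qquad F\les\tau^{\frac12},\label{eq:r1}\\
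\lambda'=p+O(\lambda),\qquad|x_0'|\les F+\tau,\label{eq:r2}\\
-C(F'+G')\le p'-K\lambda^{-3}\le-cF'+CG',\label{eq:r3}\\
\int_{\tau_1}^{\tau_2}\lambda^{k-3}|K'|\les\min_{i=1,2}\lambda(\tau_i)^k+\int_{\tau_1}^{\tau_2}\lambda^{k-1}(|\lambda'|+|x_0'|),\quad k=1,3.\label{eq:r4}
\end{gather}
In \eqref{eq:r4} one may take $\tau_1=0$, with $\lambda(0)=0$.
\end{prop}
\begin{proof}
The first three bounds in \eqref{eq:r1} and the formula for $\lambda'$ are immediate. By Lemma~\ref{lem:short}, $\int_Jr^2\lambda^{-1}\,ds\les Z_J$ on each piece of the above partition. So $G\les\tau$ by \eqref{eq:sum}.

Since $|\eps-\Phi z|\les\lambda\la y\ra$, we have $|q_3(\eps)-q_3(\Phi z)|\les|z|^2r+\lambda r^2$. As $r\ge Z^2$, it follows from \eqref{eq:Is} and \eqref{eq:avg} that $|K_s|\les|z|^2r+\lambda r^2$. Thus $\int_J|K_s|\,ds\les Z_J^3$ by Lemma~\ref{lem:short}, and \eqref{eq:sum} gives \eqref{eq:r4}. In the same way \eqref{eq:m}, \eqref{eq:m1} and \eqref{eq:avg} yield
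\[ \lambda^3p'=-\lambda p_s=K-\kappa\bar q_2(z)+O(|z|r+r^2+\lambda^3). \]
By Lemma~\ref{lem:mean} and Proposition~\ref{prop:length}, $\bar q_2(z)\asymp|z|^2$. This proves \eqref{eq:r3}.

To bound $F(\tau_1)$, let $R=\tau_1^{1/2}$ and consider times with $\tau\le\tau_1$, so that $\lambda\ll R$. The function $w(t,x)=\lambda^{-\frac12}e^{i\gamma}\te(y)$ is bounded in $H^1$, satisfies $|w|\les R^{\frac12}$ for $|x-x_0|\le2R$, and solves
\[ w_t=iw_{xx}+h,\qquad h=\lambda^{-\frac52}e^{i\gamma}(\cV\te+\cG)+if(w). \]
Let $\Omega=\omega(y)\chi((x-x_0)/R)$, where $\chi\in C_c^\infty(-2,2)$ equals one on $[-1,1]$. Then $\mathcal I=\Im\int\Omega\bar ww_x$ is $O(R)$ and
\[ \mathcal I_t=\int\Big(2\Omega_x|w_x|^2-\tfrac12\Omega_{xxx}|w|^2+\Omega_t\Im(\bar ww_x)+\Im\big(\bar h(2\Omega w_x+\Omega_xw)\big)\Big)dx. \]
The terms with $\Omega_t$, $\cG$ or $f(w)$ are $O(1)$, and those with $x$-derivatives of $\chi$ are $O(R^{-1})$. What remains is $\lambda^{-3}q_M(\te)+O(R^{-1})$. Now $q_M(g)\ge-C\|g\|_\loc^2$, and in the cross term between $\Phi z$ and $g=\te-\Phi z$ the derivative can be moved onto $\Phi z$. Hence $q_M(\te)\ge q_M(\Phi z)-C(|z|r+r^2)$. By \eqref{eq:avg} and Lemma~\ref{lem:mean},
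\[ \frac d{dt}\Big(\mathcal I-\frac{\hat q_M(z)}\lambda\Big)\ge F'-CG'-CR^{-1}. \]
Integration gives $F(\tau_1)\les R+\tau_1/R\les\tau_1^{1/2}$.

Finally, $|(\beta/\lambda)'|\les F'+G'$ by \eqref{eq:m} and \eqref{eq:mod}, so that $\beta/\lambda=\xi_0+O(F+\tau)$ for some $\xi_0$. Replace $u$ by $e^{-i(\xi_0x+\xi_0^2t)}u(t,x+2\xi_0t)$. This replaces $\beta$ by $\beta-\lambda\xi_0$ and leaves $\lambda,b,\eta,\eps$ unchanged. In particular $|\beta|+\|\te\|_\Hd\les\lambda$ still holds, and with it all the estimates above. Now $x_0'=-2\beta/\lambda+O(\lambda)=O(F+\tau)$.
\end{proof}

\section{The reduced system and the proof of the trichotomy}\label{sec:ode}

\begin{proof}[Proof of Theorem~\ref{thm:tri}]
The three cases exclude each other. Assuming that (i) fails, we use only \eqref{eq:n} and Proposition~\ref{prop:red}. Set
\[ e=p^2+\frac K{\lambda^2},\qquad\mu(\tau)=\tau^{\frac12}+\sup_{(0,\tau]}\Big(|p|+\frac{|K|^{\frac12}}\lambda\Big),\qquad\lambda_*(\tau)=\sup_{(0,\tau]}\lambda. \]
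Then $\mu$ is bounded and increasing, $|\lambda'|+|x_0'|\les\mu$, and $\lambda\les\mu\tau$.

\smallskip\noindent{\bf (A):} The energy $e$ converges. By \eqref{eq:r2} and \eqref{eq:r3},
\[ |e'|\les|p|(F'+G')+\lambda^{-2}(|K|+|K'|),\qquad(\lambda p)'=e+O(\lambda(F'+G')). \]
With \eqref{eq:r1} and \eqref{eq:r4}, the first relation gives a number $e_0$ with $e=e_0+O(\mu\tau^{\frac12})$. The second one and $(\lambda^2)'=2\lambda p+O(\lambda^2)$ then yield
\begin{equation}\label{eq:vir}
\lambda^2=e_0\tau^2+O(\mu\tau^{\frac52}).
\end{equation}
Thus $e_0\ge0$, and if $e_0>0$ we are in case (ii). From now on $e_0=0$.

\smallskip\noindent{\bf (B):} The bound $\mu\les\tau^{\frac12}$. Fix a small $\tau_1$ and define $\theta>0$ by $\theta^2=\mu(2\tau_1)\tau_1^{1/2}\ge\tau_1$. On $(0,2\tau_1]$ we have $|e|\les\theta^2$, $|x_0'|\les\theta$, and $\lambda\les\theta\tau_1$ by \eqref{eq:vir}. We claim that $-K(\tau_1)\le C_1\theta^2\lambda(\tau_1)^2$ for a large constant $C_1$.

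Suppose not. Then $|p(\tau_1)|\gg\theta$, and we move $\tau$ away from $\tau_1$ in the direction in which $\lambda$ decreases. As long as $|\tau-\tau_1|\le\tau_1/2$, $K\le K(\tau_1)/2$ and $\lambda\le\lambda(\tau_1)$, we have $p^2=e-K\lambda^{-2}\ge C_1\theta^2/4$. So $\lambda$ keeps decreasing, with $|\lambda'|\gtrsim\sqrt{C_1}\,\theta\gtrsim|x_0'|$. By \eqref{eq:r4},
\[ |K-K(\tau_1)|\les\lambda(\tau_1)^3\les\theta^2\lambda(\tau_1)^2\le C_1^{-1}|K(\tau_1)|. \]
The conditions on $K$ and $\lambda$ therefore persist. But then $\lambda$ vanishes within a time $O(\tau_1/\sqrt{C_1})$, which is absurd for large $C_1$.

The claim implies $p^2+|K|\lambda^{-2}\les\theta^2$ at $\tau_1$. Hence $Y(\tau)=\mu(\tau)\tau^{-\frac12}$ satisfies $Y(\tau)^2\le CY(2\tau)$. By induction over dyadic intervals $Y$ is bounded. In particular, $\lambda\les\tau^{\frac32}$ and $p\to0$.

\smallskip\noindent{\bf (C):} The divergence of the integral. Suppose that $\int_0\tau\lambda_*^2\lambda^{-3}\,d\tau<\infty$. Since $K(0+)=0$, \eqref{eq:r4} gives
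\begin{equation}\label{eq:K}
|K(\tau)|\les\lambda_*(\tau)^2\int_0^\tau(|\lambda'|+|x_0'|).
\end{equation}
In particular, $\Theta(\tau)=\tau+\int_0^\tau|K|\lambda^{-3}$ is finite. We now use the sign in \eqref{eq:r3}. Since $p(0+)=0$, integration yields
\[ \lambda'+cF\le C\Theta. \]
As $\lambda\ge0$ and $\lambda(0)=0$, this implies both $\int_0^\tau|\lambda'|\les\tau\Theta$ and $\int_0^\tau F\les\tau\Theta$. By \eqref{eq:r2} and \eqref{eq:K} we get $|K|\les\lambda_*^2\tau\Theta$, and so
\[ \Theta(\tau)\le\tau+C\Theta(\tau)\int_0^\tau\tau'\lambda_*^2\lambda^{-3}\,d\tau'. \]
Hence $\Theta\les\tau$ and $\lambda\les\tau^2$ for small $\tau$. But then $\tau\lambda_*^2\lambda^{-3}\ge\tau/\lambda\gtrsim\tau^{-1}$ is not integrable. This contradiction proves (iii).
\end{proof}

\section{Constructing the solutions: A single collision}\label{sec:one}

All functions in this section and the next are even. We reverse time, so that the soliton emerges from the singularity and loses mass to the packets. The part $U$ of the solution which is not in the packets will have mass slightly below $M(Q)$. It can then be controlled by the four numbers
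\[ K=M(Q)-M(U),\qquad E=E(U),\qquad V=\|yU\|_2^2,\qquad\Pi=4\Im\int y\bar UU_y. \]
Let $D=EV-\Pi^2/32$, $Q_\lambda=\lambda^{-\frac12}Q(\cdot/\lambda)$, $\lambda(U)=\|Q'\|_2/\|U_y\|_2$ and $\gamma(U)=\arg\int UQ_{\lambda(U)}$.

\begin{lemma}\label{lem:var}
Let $b>0$ be small, and let $U\in\Sigma$ satisfy
\begin{equation}\label{eq:good}
b^2\les K\le\tfrac12M(Q),\qquad E\les b^2,\qquad V\les1.
\end{equation}
Then $K\les b^2$, $|\Pi|\les b$, $\lambda=\lambda(U)\asymp1$, $\|U-e^{i\gamma(U)}Q_\lambda\|_{H^1}\les b$, and
\begin{equation}\label{eq:pinch}
(1-Cb)\frac{KV}{2D}\le\lambda^2\le(1+Cb^{\frac12})\frac V{V_Q}.
\end{equation}
\end{lemma}
\begin{proof}
Since $\|Q'\|_2^2=\frac12M(Q)$, the sharp Gagliardo--Nirenberg inequality \cite{W1} reads
\begin{equation}\label{eq:GN}
2\lambda^2E\ge K\Big(1-\frac K{2M(Q)}\Big).
\end{equation}
Thus $\lambda\gtrsim1$. The uncertainty principle gives $\lambda\les1$, and so $K\les b^2$. Rescale to $\lambda=1$. By the variational characterization of $Q$ and evenness, $g=e^{-i\gamma(U)}U-Q$ is small in $H^1$. It satisfies $\la g,iQ\ra=0$ and $|\la g,Q\ra|+|\la g,Q''\ra|\les K+\|g\|_{H^1}^2$. Now $L_-$ is coercive on $Q^\perp$. The form $L_+$ is nonnegative on $Q^\perp$, and its even null vectors are the multiples of $\Lambda Q$, see \cite{W2}. Since $\la\Lambda Q,Q''\ra\ne0$, expanding $E+\frac12M$ gives $\|g\|_{H^1}^2\les E+K^2\les b^2$.

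Restricting $V$ to $|y|\le b^{-\frac12}$ proves the upper bound in \eqref{eq:pinch}. With $a=\Pi/(8V)$, the function $e^{-iay^2}U$ has energy $D/V$. By \eqref{eq:GN} we have $D>0$, so $|\Pi|+|a|\les b$. The lower bound is \eqref{eq:GN} for this function.
\end{proof}

If $\cE(U)=G$, then the conservation laws and the virial identity become
\begin{equation}\label{eq:laws}
\begin{aligned}
K_s&=2\la U,iG\ra,&E_s&=\la f(U),iG\ra-\la U_y,iG_y\ra,\\
V_s&=\Pi-2\la y^2U,iG\ra,\qquad&\Pi_s&=16E+8\la\Lambda U,G\ra.
\end{aligned}
\end{equation}

We now define a packet of small amplitude $\delta$. Let $b=\delta^{\frac32}$, let $\zeta\in\C$ with $|\zeta|\le1$, and let $s_0<0$ with $|s_0|\asymp b^{-1}$. Fix $R_0$ and an even $\chi\in C_c^\infty(R_0^{-1}<|\xi|<R_0)$ which equals one near the supports of $g^\pm$. Let $h^\pm(\theta,\xi)$ solve \eqref{eq:NLS} with data $\zeta\delta g^\pm$ at the times $\theta_-=-1/s_0$ and $\theta_+=0$, respectively. All their Sobolev norms are $O(\delta)$ for $|\theta|\le1$. Set
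\[ w=\cT(\chi h^-)\quad\text{for }s_0\le s\le-1,\qquad w=\cT(\chi h^+)\quad\text{for }s\ge1. \]
The equation is local, so all time derivatives of $h^\pm$ at $\theta_\pm$ vanish off $\supp g^\pm$. By Taylor's formula and \eqref{eq:lens}, for all $m$,
\begin{equation}\label{eq:packet}
\begin{gathered}
\supp w\subset\{|s|/R_0\le|y|\le R_0|s|\},\qquad|w|+|w_y|\les\delta|s|^{-\frac12},\\
\|\cE(w)\|_\Sigma\le C_m|s^{-1}+\theta_\pm|^m\quad\text{for }\pm s\ge1.
\end{gathered}
\end{equation}

Call a quantity {\em negligible} if it is $O(\delta^m)$ for every $m$. Let $\sigma\asymp\delta^{-1/100}$ and $s_0\le s_-<-\sigma<\sigma<s_+\les b^{-1}$. The other packets will form a smooth background $Y$ on $[s_-,s_+]$, compactly supported in $y$, with
\begin{equation}\label{eq:Y}
\supp Y\subset\{|y|\ge\mu^{-1}\},\qquad|Y|+|Y_y|\les|y|^{-\frac12},\qquad\|\cE(Y)\|_\Sigma\text{ negligible}.
\end{equation}
Here $\mu>0$ is a parameter, and we assume that $\epsilon:=\mu^2/b+\delta^{\frac14}$ is small.

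\begin{prop}\label{prop:kick}
Let $u$ be a solution for which $U=u-w-Y$ satisfies \eqref{eq:good} at $s_-$. Then $u$ exists on $[s_-,-\sigma]$, \eqref{eq:good} holds there with new constants, and on this interval
\begin{equation}\label{eq:drift}
\int\big(b^{-2}|K_s|+b^{-2}|E_s|+b^{-1}|\Pi_s-16E|+|V_s-\Pi|\big)\,ds\les\epsilon.
\end{equation}
Suppose in addition that the packet is {\em matched}, which means that
\[ \lambda(U(-\sigma))=1,\qquad\zeta=e^{i\gamma(U(-\sigma))+i\sigma}. \]
Then $u$ exists up to $s_+$, the same conclusions hold on $[\sigma,s_+]$, and for $|s|\le\sigma$ one has $\|u-Y-\zeta e^{is}Q\|_{H^1}\les\delta$. The increments from $-\sigma$ to $\sigma$ are
\begin{equation}\label{eq:kick}
\Delta K=2\delta^3+O(\epsilon b^2),\quad\Delta E=\delta^3+O(\epsilon b^2),\quad\Delta\Pi=O(\epsilon b),\quad\Delta V=O(\epsilon).
\end{equation}
\end{prop}
\begin{proof}
{\bf (A):} The times $|s|\ge\sigma$. With $W=w+Y$,
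\[ -\cE(U)=[f(U+W)-f(U)-f(W)]+[f(W)-f(w)-f(Y)]+\cE(w)+\cE(Y). \]
This is supported in $|y|\gtrsim\sigma$. As long as \eqref{eq:good} holds, $U$ is $O(b)$ in $H^1$ of that region by Lemma~\ref{lem:var}. By \eqref{eq:laws}, the integrand of \eqref{eq:drift} is then $O(b^{-1}\|\cE(U)\|_{H^1}+\|y\cE(U)\|_2)$. The first bracket contributes
\[ O\big((b+\|W\|_{W^{1,\infty}})^4\big)=O(b^4+\delta^4s^{-2}+\mu^2), \]
whose integral is $O(\epsilon)$. The second bracket is supported where $|y|\asymp|s|\gtrsim\mu^{-1}$, and its $H^1$ norm is $O(\delta s^{-2})$. It contributes $O(\delta\mu/b)=O(\delta^{\frac14})$ to the integral. The last two terms are negligible. This proves \eqref{eq:drift}, which in turn propagates \eqref{eq:good} by continuity, since $|s|\les b^{-1}$.

\smallskip\noindent{\bf (B):} The solution for $|s|\le\sigma$. By phase invariance we take $\zeta=1$. Write
\[ v=u-Y=e^{is}(Q+\delta\psi+r), \]
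with $\psi$ from Proposition~\ref{prop:wave}. Since $\|h^\pm-\delta e^{i\theta\partial^2}g^\pm\|_{H^1}\les\delta b+\delta^5$, the function $w-\delta e^{is}\psi$ at $s=\pm\sigma$ is $O(\delta^{\frac52})$ in $H^1$. Outside of $|y|\asymp\sigma$ both $w$ and $\psi$ are negligible in $\Sigma$ at these times. In particular $\|r(-\sigma)\|_{H^1}\les\delta^{\frac32}$. As long as $\|r\|_{H^1}\le\delta$, the error $G=\cE(v)$ is supported in $|y|\ge\mu^{-1}$ and
\[ \|G\|_{H^1}\les(\delta^4+\mu^2)\delta\les\delta^{\frac52},\qquad\|yG\|_2\les\delta^{\frac32}(1+\|yv\|_2). \]
From $r_s=\cL r+iN(\delta\psi+r)-ie^{-is}G$ and the bound on $e^{s\cL}$ we obtain, by continuity,
\begin{equation}\label{eq:r}
\|r\|_{H^1}\les\sigma^3\delta^{\frac32},\qquad r_s=\cL r+i\delta^2N_2(\psi)+O_{H^1}(\sigma^3\delta^{\frac52}).
\end{equation}
At $s=\pm\s igma$ we may replace $U$ by $\tilde U=e^{is}(Q+r)$. This changes $K,E$ by $O(\sigma^3\delta^4)$, and $\Pi,V$ by $O(\sigma^2\delta^{\frac52})$.

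\smallskip\noindent{\bf (C):} Mass and energy. Both $M(v)$ and $E(v)$ change by $O(\sigma\delta^{\frac72})$. The forms $\la g,ih\ra$ and $\la g,Lh\ra$ are invariant under $e^{s\cL}$. At $s=\pm\sigma$, up to negligible terms,
\[ M(v)=M(\tilde U)-2\delta\la r,i\psi^\sharp\ra-\delta^2\la\psi,i\psi^\sharp\ra. \]
The last term is constant, and by \eqref{eq:r}
\[ \Delta\la r,i\psi^\sharp\ra=\delta^2\int_{-\sigma}^\sigma\la N_2(\psi),\psi^\sharp\ra\,ds+O(\sigma^4\delta^{\frac52})=-\delta^2+O(\sigma^4\delta^{\frac52}). \]
Hence $\Delta K=2\delta^3+O(\sigma^4\delta^{\frac72})$. Similarly, at $s=\pm\sigma$,
\[ (E+\tfrac12M)(v)=(E+\tfrac12M)(\tilde U)+\delta\la r,L\psi\ra+\tfrac12\delta^2\la\psi,L\psi\ra+O(\delta^4). \]
This time the main term $\la iN_2(\psi),L\psi\ra=\frac d{ds}F_3(\psi)$ has a negligible integral. So $\Delta E-\frac12\Delta K=O(\sigma^4\delta^{\frac72})$. Note that $\sigma^4\delta^{\frac12}\le\epsilon$.

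\smallskip\noindent{\bf (D):} The variance. The function $\cE(\tilde U)-G$ is $O(\delta^2|\psi|)$ pointwise and $O(\delta^2)$ in $H^1$. Apply \eqref{eq:laws} to $\tilde U$. As long as $V\les1$, we find successively $|E|\les\sigma\delta^2$, $|\Pi_s|\les\sigma\delta^2$ and $|V_s|\les b$. Thus $\Delta\Pi=O(\sigma^2\delta^2)$ and $\Delta V=O(\sigma b)$. This proves \eqref{eq:kick}. In particular \eqref{eq:good} holds at $\sigma$, and (A) applies on $[\sigma,s_+]$.
\end{proof}

\section{Constructing the solutions: The sequence of collisions}\label{sec:many}

Let $\ell$ be as in Theorem~\ref{thm:exist}, and $t_j=q^j$ with a small $q$ to be fixed shortly. The $j$th collision will take place at time $t_j$ and raise the energy of $U$ by $e_j=\ell(t_j)^2t_j^{-2}$. Accordingly, set
\[ E_0=\sum_{t_j<t}e_j,\qquad V_0=8\sum_{t_j<t}e_j(t-t_j)^2,\qquad\Pi_0=\frac{dV_0}{dt},\qquad\lambda_0=\Big(\frac{V_0}{V_Q}\Big)^{\frac12}, \]
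\[ D_0=E_0V_0-\frac{\Pi_0^2}{32}=4\sum_{t_i,t_j<t}e_ie_j(t_i-t_j)^2. \]
Then $E_0\asymp\ell^2t^{-2}$, $\Pi_0\asymp\ell^2t^{-1}$, $\lambda_0\asymp\ell$ and $D_0\asymp\ell^4t^{-2}$, with constants depending on $q$. Also, $\lambda_0(t_j)/\ell(t_j)$ has a positive limit. The step function $D_0$ jumps by $e_jV_0(t_j)$ at $t_j$.

Fix a large $j_0$ and let $n>j_0$. All constants will be independent of $j_0$ and $n$. The parameters $\pi=(\mu_j,\zeta_j)_{j_0\le j\le n}$ range over the compact convex set $\mathcal P$ given by
\[ \tfrac12\lambda_0(t_j)\le\mu_j\le2\lambda_0(t_j),\qquad|\zeta_j|\le1. \]
Let $\delta_j=(\mu_j^2e_j)^{\frac13}$. The choice of $\ell$ enters through
\begin{equation}\label{eq:summ}
\sum_j\frac{\delta_j}{\mu_j}\asymp\sum_j\Big(\frac{\ell(t_j)}{t_j^2}\Big)^{\frac13}\les1.
\end{equation}
Define $w_j(t,x)=\mu_j^{-\frac12}w\big((t-t_j)/\mu_j^2,x/\mu_j\big)$, where $w$ is the packet with the data $\delta_j$, $\zeta_j$ and $s_0=-t_j/\mu_j^2$. The $j$th {\em stage} is the interval $[q^{\frac12}t_j,q^{-\frac12}t_j]$. It contains the {\em window} $(t_j^-,t_j^+)$, where
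\[ t_j^\pm=t_j\pm\ell(t_j)^2\big(\ell(t_j)^2e_j\big)^{-\frac1{300}}=:t_j\pm\sigma_j\mu_j^2. \]

\begin{lemma}\label{lem:back}
If $q$ is small and $j_0$ is large, then during the $j$th stage the function $\sum_{i\ne j}w_i$, written in the variables of $w_j$, satisfies \eqref{eq:Y} with $\mu=\mu_j$. Moreover, $\epsilon\les t_j^{1/2}$.
\end{lemma}
\begin{proof}
The packet $w_i$ is supported where $|x|$ is within a factor $R_0$ of $d_i=|t-t_i|/\mu_i$. For $i\ne j$, $|t-t_i|$ is within a factor two of $\max(t,t_i)$. Since $\ell(t)/t^2$ increases, $d_{i'}/d_i\ge c/q$ for $i'>i$, with an absolute constant $c$. So these supports are disjoint for small $q$, and they lie in $|x|\ge1$ for large $j_0$. By \eqref{eq:packet} and $\delta_i\les\mu_i$ we have $|w_i|+|\partial_xw_i|\les|x|^{-\frac12}$.

Because of the disjointness, the error of the sum is $\sum_{i\ne j}\cE(w_i)$. The quantity $|s^{-1}+\theta_\pm|$ in \eqref{eq:packet} is $O(t\mu_i^2t_i^{-2})=O(t\mu_i)$ for $i<j$, and $O(\mu_i)$ for $i>j$. Rescaling costs only fixed powers of $\mu_i$ and $\mu_j$. The error is therefore $O(t_j^m)$ for all $m$, which is negligible. Finally, $\mu_j^2\delta_j^{-3/2}\asymp t_j$ and $\delta_j\les t_j^2$.
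\end{proof}

Let $u_\pi$ be the solution which at the time $t^{(n)}=q^{\frac12}t_n$ equals
\[ (1-\eta)e^{iax^2}Q_{\lambda_0}+\sum_jw_j,\qquad a=\frac{\Pi_0}{8V_0},\qquad\big(1-(1-\eta)^2\big)M(Q)=\frac{2D_0}{V_Q}, \]
with $\eta>0$ small. Outside of the windows let $U=u_\pi-\sum_jw_j$, and put $\Theta=KV_Q/(2D_0)$.

\begin{lemma}\label{lem:ind}
Let $t^{(n)}\le t\le t_*:=q^{-\frac12}t_{j_0}$, and assume that each packet with $t_j^-<t$ is matched. Then $u_\pi$ exists up to time $t$. If $t$ lies in no window, then
\begin{equation}\label{eq:ind}
\frac E{E_0},\quad\frac\Pi{\Pi_0},\quad\frac V{V_0},\quad\Theta,\quad\frac{\lambda(U)}{\lambda_0}\quad\text{are all equal to }1+O(t^{\frac12}).
\end{equation}
\end{lemma}
\begin{proof}
Since $E((1-\eta)Q)=\eta M(Q)+O(\eta^2)$, this holds at $t^{(n)}$. Assume that the five ratios lie in $[\frac12,2]$ at the beginning of each stage which has begun by the time $t$. Then Proposition~\ref{prop:kick} applies to these stages with uniform constants. By \eqref{eq:drift} and \eqref{eq:kick}, the triple $(E,\Pi,V)$ obeys the same linear equations and jumps as $(E_0,\Pi_0,V_0)$, up to errors of relative size $O(t_j^{1/2})$ in the $j$th stage. Summing geometric series proves \eqref{eq:ind} for the first three ratios, and therefore for $D/D_0$. Now \eqref{eq:pinch} reads
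\begin{equation}\label{eq:pinch2}
(1-Ct^{\frac12})\Theta\le\lambda(U)^2/\lambda_0^2\le1+Ct^{\frac12}.
\end{equation}
Across the $j$th window $D_0$ increases by $e_jV_0(t_j)$. By \eqref{eq:kick}, the matching condition and \eqref{eq:pinch2}, the quantity $\frac12V_QK$ increases by
\[ V_Q\mu_j^2e_j\big(1+O(t_j^{1/2})\big)\ge(1-Ct_j^{1/2})\,\Theta(t_j^-)\,e_jV_0(t_j). \]
Together with \eqref{eq:drift}, this shows that $\Theta$ loses at most a factor $1-Ct_j^{1/2}$ during the $j$th stage. Hence $\Theta\ge1-Ct^{\frac12}$, and \eqref{eq:pinch2} gives the rest of \eqref{eq:ind}. For large $j_0$ our assumption thus passes to the next stage.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
We first aim the packets. Let $\mathcal P_j$ be the set of those $\pi\in\mathcal P$ for which $u_\pi$ exists and obeys $\|u_\pi\|_{H^1}\le\ell(t^{(n)})^{-2}$ on $[t^{(n)},t_j^-]$, and for which $U=U(t_j^-)$ satisfies
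\[ \tfrac12\lambda_0(t_j)\le\lambda(U)\le2\lambda_0(t_j),\qquad\Big|\int UQ_{\lambda(U)}\Big|\ge\tfrac12M(Q). \]
By the local theory in $H^1$ this set is closed, and $\pi\mapsto(\lambda(U),e^{i\gamma(U)+i\sigma_j})$ is continuous on it. By Tietze's theorem this map extends continuously to $\mathcal P$, with values in the $j$th factor of $\mathcal P$. The product of these extensions has a fixed point $\pi$ by Brouwer's theorem. If all packets with index $i>j$ are matched for this $\pi$, then $\pi\in\mathcal P_j$ by Lemmas~\ref{lem:ind} and~\ref{lem:var}, and so the $j$th packet is matched as well. By downward induction all of them are.

Denote this solution by $u_n$. By Lemmas~\ref{lem:ind} and~\ref{lem:var}, Proposition~\ref{prop:kick} and \eqref{eq:summ}, for each $t\in[t^{(n)},t_*]$ there is a phase $\gamma$ with
\begin{equation}\label{eq:final}
\lambda_0(t)\big\|\partial_x\big(u_n(t)-e^{i\gamma}Q_{\lambda_0(t)}\big)\big\|_2\les t^{\frac12}.
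\end{equation}
Moreover $\|u_n\|_2\le\|Q\|_2+C\sum_j\delta_j$, which gives \eqref{eq:mass}, with room to spare, for large $j_0$. Since $\|xw_j(t_*)\|_2\les\delta_j/\mu_j$, the sequence $u_n(t_*)$ is bounded in $\Sigma$, and a subsequence converges in $L^2$. On compact subintervals of $(0,t_*]$ the $u_n$ are bounded in $H^1\subset L^\infty$. By Gronwall's inequality the subsequence converges there in $L^2$ to a solution $u\in C((0,t_*],\Sigma)$. The bound \eqref{eq:final} survives the weak limit, so $\|u_x(t)\|_2\asymp\ell(t)^{-1}$. The desired solution is $\bar u(t_*-t)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:global}]
Write $v=\cT u$ with $u\in C([-1,0),\Sigma)$. Then $\|v(t)\|_6^6=t^{-2}\|u(-1/t)\|_6^6$, that is,
\[ \|v_x(t)\|_2^2-2E(v)=t^{-2}\big(\|u_x(-1/t)\|_2^2-2E(u)\big). \]
If $u$ extends past time zero, or is of type (i) or (ii), then $v$ is bounded. In case (iii) we get $\|v_x(t)\|_2\gtrsim t^{\frac12}$, and the exponents are related by $a=\nu-1$. The value $a=0$ is attained by $e^{it}Q$, and the values $a\ge1$ by the transforms of the solutions in Theorem~\ref{thm:exist}.
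\end{proof}

\section{Local estimates for the linearized flow}\label{sec:est}

We recall what is needed from \cite{KS1}. For $k\in\R$ let $\omega=1+k^2$, and let $\binom{U_k}{V_k}$ be the scattering solution $e_+(\cdot,k)$ of $\mathcal He=\omega e$. Set
\[ \hat g(k)=(2\pi)^{-\frac12}\int(g\,\overline{U_k}-\bar g\,\overline{V_k})\,dy. \]
This map is bounded on $L^2$, vanishes on $X_0$, and turns $\cL$ into multiplication by $-i\omega$. For vectors $\binom g{\bar g}$ the two halves of the essential spectrum give conjugate contributions, and \cite[Proposition~6.9, Corollary~6.10]{KS1} take the form
\begin{equation}\label{eq:four}
e^{s\cL}P_cg=(2\pi)^{-\frac12}\int\Big(e^{-is\omega}\hat gU_k+\overline{e^{-is\omega}\hat gV_k}\Big)\,dk.
\end{equation}
By \cite[Lemma~6.3]{KS1}, the scattering solutions vanish at $k=0$, where the transmission and reflection coefficients are smooth and equal to $0$ and $-1$. Their asymptotics give
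\begin{equation}\label{eq:UV}
|U_k(y)|+|V_k(y)|\les\min(1,|k|\la y\ra).
\end{equation}
Finally, \cite[Lemma~6.11, Proposition~8.1]{KS1} imply
\begin{equation}\label{eq:decay}
\|e^{s\cL}P_cg\|_{(-2)}\les\la s\ra^{-\frac32}\|g\|_{(2)}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:number}]
For $\tau\in\R$ let $R(\tau)=(\tau-\cL)^{-1}P_c$ and $R_0(\tau)=(\tau-\cL_0)^{-1}$. The former is uniformly bounded on $L^2$ and $H^1$. By its explicit kernel, the latter has norm $O(\la\tau\ra^{-1})$ on every $H^j_m$. The resolvent identity gives
\begin{equation}\label{eq:res}
R=R_0P_c+R_0\cV(P_c+R\cV)R_0.
\end{equation}
The last term is localizing, with bounds $O(\la\tau\ra^{-2})$. Since $\frac1\pi\,{\rm p.v.}\int R_0\,d\tau=-i$ strongly, the operator
\[ S=\frac1\pi\,{\rm p.v.}\int_\R R(\tau)\,d\tau \]
is well-defined, and $S+i$ is localizing. It commutes with $\cL$ and satisfies $\widehat{Sg}=-i\hat g$, whence $S^2=-P_c$. By \eqref{eq:four}, $\la iP_cg,h\ra=\la i\hat g,\hat h\ra$. Consequently,
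\[ \la\cN g,h\ra=\la\hat g,\hat h\ra,\qquad\la\cN g,\cL g\ra=0,\qquad\la(L-\cN)P_cg,P_cg\ra=\|k\hat g\|_2^2. \]
The first identity shows the symmetry, and the second one gives \eqref{eq:cons} by density. For $g=P_cg$, the left-hand side of the third is $\|g'\|_2^2+O(\|g\|_{(-2)}^2)$. Also, $|g(y)|\les\la y\ra^{\frac12}\|k\hat g\|_2$ by \eqref{eq:four} and \eqref{eq:UV}. This proves \eqref{eq:coer}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:D}]
Since $\cL^2\Phi=-\Phi$, we have $P_0\Phi=0$. Formula \eqref{eq:res} extends $R(\tau)$ to all $L^2_m$, and $R(\tau)\Phi=(1+\tau^2)^{-1}(\tau+\cL)\Phi$. Integration gives $S\Phi=\cL\Phi$, which is the first claim. Define
\[ \cD=(\cL^2+1)(\cL^2-1)^{-1}P_c=P_c-R(1)+R(-1). \]
By \eqref{eq:res}, $\cD=\cD_0+\cD_1$. Here $\cD_1$ is localizing and compact from $L^2_{-5}$ to $L^2_{-2}$, and $\cD_0$ is the ordinary Fourier multiplier with symbol $d(k)=(\omega^2-1)/(\omega^2+1)$. Since $|d(k)|+|kd'(k)|\les|k|$, we obtain \eqref{eq:D1}.

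Next, $1/d=1+k^{-2}-(2+k^2)^{-1}$. So if $\cD_0g=h$, then up to an affine function
\[ g=h-\int_0^y(y-y')h(y')\,dy'-(2-\partial_y^2)^{-1}h, \]
and the right-hand side is bounded from $L^2_{-2}$ to $L^2_{-5}$. If \eqref{eq:D2} fails, then, as $\cD\Phi=0$, there are $g_n$ with $\|g_n\|_\loc=1$, $P_0g_n=0$, $z(g_n)=0$ and $\|\cD g_n\|_{(-2)}\to0$. By the last formula and the compactness of $\cD_1$, a subsequence converges in $L^2_{-5}$ to some $g\ne0$ with $z(g)=0$ and $(\cL^2+1)g=0$. Both $(g_1,L_+g_1)$ and $(L_-g_2,g_2)$ are tempered solutions of the system in Proposition~\ref{prop:length}. At each end of the line that system has a basis behaving like $1$, $y$, $e^{\pm\sqrt2y}$, see \cite[Lemmas~5.2--5.5]{KS1}. Subtracting a combination of the $(A_j,B_j)$ therefore leaves a bounded solution, which must vanish. Thus $g\in\Ran\Phi$, and $z(g)=0$ forces $g=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:smooth}]
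By Plancherel's theorem in the variable $k^2$ and the embedding $\dot H^{\frac14}(\R)\subset L^4(\R)$, the integral $\int e^{-isk^2}a(k)\,dk$ is bounded in $L^2_s$ by $C\||k|^{-\frac12}a\|_2$, and in $L^4_s$ by $C\|a\|_2$. Apply this to \eqref{eq:four} for fixed $y$, and use \eqref{eq:UV} and Minkowski's inequality. The result is
\begin{equation}\label{eq:hom}
\|e^{s\cL}P_cg\|_{L^2_sL^2_{-2}}\les\|\hat g\|_2\les\|g\|_2,\qquad\|e^{s\cL}P_cg\|_{L^4_sL^2_{-2}}\les\|k\hat g\|_2\les\|g\|_\Hd.
\end{equation}
Both \eqref{eq:hom} and \eqref{eq:decay} remain true with $S$ in place of $P_c$.

Now freeze the frame. Let $\mu_s=a_1\mu$, $c_s=a_2\mu$, $\sigma_s=\mu^2$, with $\mu=1$ and $c=\sigma=0$ at $s_0$, and write $g(s,y)=\mu^{\frac12}w(\sigma,\mu y+c)$. Since $|\mu-1|+|c|\les\delta_0$, this changes all norms by bounded factors, and $\|P_0w\|_2\les\|P_0g\|_2+\delta_0\|w\|_{(-2)}$. The equation becomes
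\[ w_\sigma=\cL w+\vartheta(\sigma)iw+\cV_1(\sigma)w+\tilde G_1+\tilde G_2. \]
Here $\vartheta=1+(a_3-1)\mu^{-2}=O(\delta_0)$, and $\cV_1$ is an exponentially decaying potential of size $\delta_0$. Apply $P_c$ and write $i=-S+(S+i)$. The propagator of $\cL-\vartheta S$ on $\Ran P_c$ is
\[ e^{(\sigma-\sigma')\cL}(\cos\phi\,P_c-\sin\phi\,S),\qquad\phi=\int_{\sigma'}^\sigma\vartheta. \]
In Duhamel's formula we estimate the data and $\tilde G_2$ by \eqref{eq:hom}. We estimate $\tilde G_1$ and $(\vartheta(S+i)+\cV_1)w$ by \eqref{eq:decay} and Young's inequality, which works in every $L^p_\sigma$. The last term is $O(\delta_0\|w\|_{(-2)})$ in $L^2_2$ and is absorbed for small $\delta_0$.
\end{proof}

\section{The scattering lengths and the three-wave coefficient}\label{sec:coef}

\begin{proof}[Proof of Proposition~\ref{prop:length}]
Let $X=\partial_y+\tanh2y=Q\partial_yQ^{-1}$ and $c=\cosh^{-2}2y$. Then $L_-=X^*X$ and
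\begin{equation}\label{eq:mirror}
XL_+X^*=(X^*)^2X^2.
\end{equation}
This is the critical case of an identity of Chang, Gustafson, Nakanishi and Tsai \cite{CGNT}; see \cite{Kim} for a related fourth order reduction. To check it, note that $XX^*=L_-+4c$ and $L_+=L_--12c$. The difference of the two sides is thus
\[ (L_-+4c)^2-L_-^2-12XcX^*+4X^*cX, \]
which vanishes because $c'=-4c\tanh2y$.

Suppose that $g$ solves
\begin{equation}\label{eq:g}
(\cosh(2y)g'')''=\cosh(2y)g.
\end{equation}
Then $h=g''/Q$ satisfies $(X^*)^2X^2h=h$. By \eqref{eq:mirror}, the functions $A=X^*h=-g'''/Q$ and $B=L_+A$ satisfy $L_-B=A$.

We solve \eqref{eq:g} by a Barnes integral. Let
\[ \Gamma_*(p)=\frac{\Gamma(\frac{1+p}4)^2\,\Gamma(\frac{1+\sqrt2+p}4)}{\Gamma(\frac{3+\sqrt2+p}4)},\qquad H(p)=\Gamma_*(p)\Gamma_*(-p)\,{\rm trig}\frac{\pi p}4, \]
where trig is either $\sin$ or $\cos$. The function $H$ decays exponentially in vertical strips, and its only poles in $|\Re p|\le2$ are double poles at $\pm1$. With $P(p)=p^2(p^2-2)$, the functional equation of $\Gamma$ gives
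\begin{equation}\label{eq:rec}
P(p-1)H(p-2)+P(p+1)H(p+2)=0.
\end{equation}
Set $g(y)=\frac1{2\pi i}\int_{i\R}e^{py}H(p)\,dp$, which is real, and odd or even, respectively. The difference of the two sides of \eqref{eq:g} equals
\[ \frac1{4\pi i}\int_{i\R}\big(P(p+1)e^{(p+2)y}+P(p-1)e^{(p-2)y}\big)H(p)\,dp. \]
Move the contour to $\Re p=-2$ in the first term and to $\Re p=2$ in the second. The double zero of $P$ cancels the pole on the way, and the sum vanishes by \eqref{eq:rec}.

Moving the contour in the definition of $g$ to $\Re p=-2$ shows that
\[ g(y)=Ce^{-y}(y+c_0)+O(e^{-2y}),\qquad C\ne0, \]
together with all derivatives. Here $c_0$ is the logarithmic derivative of $(p+1)^2H(p)$ at $p=-1$. After normalization $A$, and hence $B$, equals $y+c_0-3+O(e^{-y})$. In terms of the digamma function $\Psi=\Gamma'/\Gamma$ and $r=\sqrt2/4$, we find
\[ \mathfrak a_j=3-c_0=3-\log2+(-1)^j\frac\pi4+\frac14\Big(2\Psi(r+\tfrac12)-\Psi(r)-\Psi(r+1)\Big). \]
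Since $\Psi$ is concave, $\mathfrak a_j\ge3-\log2-\frac\pi4>0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:wave}]
For $k>0$ take the even combination of the two scattering solutions in \cite[Lemma~6.3]{KS1}. The scattering matrix is unitary and there are no embedded eigenvalues, so a multiple of it is real. The sum and the difference of its components are even real solutions of $L_+A^k=\omega B^k$, $L_-B^k=\omega A^k$, which depend smoothly on $k>0$. By \cite[Lemmas~5.2, 5.3]{KS1}, for $y\ge0$ both differ from the same function $\cos(ky+\phi(k))$ by exponentially decaying terms, and this holds with all derivatives, locally uniformly in $k$. By the same lemmas and \cite[Corollary~5.15]{KS1}, we can normalize so that $A^k,B^k=\cos ky+o(1)$ uniformly as $k\to\infty$.

For $a\in C_c^\infty(0,\infty)$ set
\[ \psi_a(s)=\int\big(A^k\Re(ae^{-is\omega})+iB^k\Im(ae^{-is\omega})\big)\,dk. \]
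This solves the linearized equation. By non-stationary phase, $e^{is}\psi_a(s)$ agrees with a free wave up to $O_\Sigma(|s|^{-m})$ as $s\to\pm\infty$. The Fourier transform of the data of that wave is a constant multiple of $a(|k|)e^{\pm i\phi(|k|)}$. So it is of the form $\cT(e^{i\theta\partial^2}g^\pm)$, and it is complex-linear in $a$. Thus $\psi=\psi_a$ and $\psi^\sharp=\psi_{ia}$ have all the stated properties, except possibly the last.

Let $\mathcal C(a)=\int F_3(\psi_a)\,ds$. Then $\int\la N_2(\psi_a),\psi_{ia}\ra\,ds$ is the derivative of $\mathcal C(e^{i\vartheta}a)$ at $\vartheta=0$. Since $\mathcal C$ is cubic, it suffices to find $a$ with $\mathcal C(a)\ne0$: the periodic function $\mathcal C(e^{i\vartheta}a)$ is then not constant, and a complex multiple of $a$ gives the value $-1$. Integration in $s$ yields
\[ \mathcal C(a)=\pi\Re\int\delta(\omega_1+\omega_2-\omega_3)\,T(k_1,k_2,k_3)\,a(k_1)a(k_2)\overline{a(k_3)}\,dk_1dk_2dk_3, \]
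\[ T=\int Q^3\big(5A^{k_1}A^{k_2}A^{k_3}+A^{k_1}B^{k_2}B^{k_3}+B^{k_1}A^{k_2}B^{k_3}-B^{k_1}B^{k_2}A^{k_3}\big)\,dy. \]
Fix $k_2$ and let $k_1\to\infty$ on the resonant set. Then $k_3-k_1\to0$, and so $T\to3\int Q^3A^{k_2}$. If this limit vanished for all $k_2>0$, then the transform of $iQ^3$ would vanish, and $iQ^3\in X_0$ by \eqref{eq:four}. This is false, since $Q^3$ is not a polynomial multiple of $Q$. Hence $T\ne0$ at a resonant triple with $\omega_1>2\omega_2$. These three frequencies admit no other resonance. Taking for $a$ a sum of three narrow nonnegative bumps at $k_1,k_2,k_3$, we obtain $\mathcal C(a)\ne0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ban} V. Banica, {\em Remarks on the blow-up for the Schr\"odinger equation with critical mass on a plane domain}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) {\bf 3} (2004), 139--170.

\bibitem{BW} J. Bourgain, W. Wang, {\em Construction of blowup solutions for the nonlinear Schr\"odinger equation with critical nonlinearity}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) {\bf 25} (1997), 197--215.

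\bibitem{BP} V. S. Buslaev, G. S. Perelman, {\em On the stability of solitary waves for nonlinear Schr\"odinger equations}, Amer. Math. Soc. Transl. Ser. 2 {\bf 164} (1995), 75--98.

\bibitem{CGNT} S.-M. Chang, S. Gustafson, K. Nakanishi, T.-P. Tsai, {\em Spectra of linearized operators for NLS solitary waves}, SIAM J. Math. Anal. {\bf 39} (2007), 1070--1111.

\bibitem{Kim} T. Kim, {\em Absence of non-threshold embedded eigenvalues for nonlinear Schr\"odinger equations}, arXiv:2610.26111.

\bibitem{KS1} J. Krieger, W. Schlag, {\em Stable manifolds for all monic supercritical focusing nonlinear Schr\"odinger equations in one dimension}, J. Amer. Math. Soc. {\bf 19} (2006), 815--920. Statements are numbered as in arXiv:math/0501126.

\bibitem{KS2} J. Krieger, W. Schlag, {\em Non-generic blow-up solutions for the critical focusing NLS in 1-D}, J. Eur. Math. Soc. {\bf 11} (2009), 1--125.

\bibitem{KST} J. Krieger, W. Schlag, D. Tataru, {\em Renormalization and blow up for charge one equivariant critical wave maps}, Invent. Math. {\bf 171} (2008), 543--615.

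\bibitem{MMR} Y. Martel, F. Merle, P. Rapha\"el, {\em Blow up for the critical gKdV equation III: exotic regimes}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) {\bf 14} (2015), 575--631.

\bibitem{MP} Y. Martel, D. Pilod, {\em Continuum of finite point blowup rates for the critical generalized Korteweg--de Vries equation}, arXiv:2601.20801.

\bibitem{MaR} Y. Martel, P. Rapha\"el, {\em Strongly interacting blow up bubbles for the mass critical nonlinear Schr\"odinger equation}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) {\bf 51} (2018), 701--737.

\bibitem{Mer} F. Merle, {\em Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity}, Comm. Math. Phys. {\bf 129} (1990), 223--240.

\bibitem{MR1} F. Merle, P. Rapha\"el, {\em The blow-up dynamic and upper bound on the blow-up rate for critical nonlinear Schr\"odinger equation}, Ann. of Math. (2) {\bf 161} (2005), 157--222.

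\bibitem{MR3} F. Merle, P. Rapha\"el, {\em Profiles and quantization of the blow up mass for critical nonlinear Schr\"odinger equation}, Comm. Math. Phys. {\bf 253} (2005), 675--704.

\bibitem{MR2} F. Merle, P. Rapha\"el, {\em On a sharp lower bound on the blow-up rate for the $L^2$ critical nonlinear Schr\"odinger equation}, J. Amer. Math. Soc. {\bf 19} (2006), 37--90.

\bibitem{MRS} F. Merle, P. Rapha\"el, J. Szeftel, {\em The instability of Bourgain--Wang solutions for the $L^2$ critical NLS}, Amer. J. Math. {\bf 135} (2013), 967--1017.

\bibitem{Per} G. Perelman, {\em On the formation of singularities in solutions of the critical nonlinear Schr\"odinger equation}, Ann. Henri Poincar\'e {\bf 2} (2001), 605--673.

\bibitem{Ra} P. Rapha\"el, {\em Stability of the log-log bound for blow up solutions to the critical non linear Schr\"odinger equation}, Math. Ann. {\bf 331} (2005), 577--609.

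\bibitem{W1} M. I. Weinstein, {\em Nonlinear Schr\"odinger equations and sharp interpolation estimates}, Comm. Math. Phys. {\bf 87} (1983), 567--576.

\bibitem{W2} M. I. Weinstein, {\em Modulational stability of ground states of nonlinear Schr\"odinger equations}, SIAM J. Math. Anal. {\bf 16} (1985), 472--491.

\end{thebibliography}

\end{document}
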